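\documentclass[11pt,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Dp}{\Delta_\phi}
\newcommand{\br}{\bar\rho}
\newcommand{\eps}{\varepsilon}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\wt}{\widetilde}
\newcommand{\hyp}{{}_2F_1}

\title[Minimal Models and the Bootstrap Bound]{Minimal Models and the
Two-Dimensional Bootstrap Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
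We prove that the optimal bound on the scalar gap in the two-dimensional
conformal bootstrap is $(8\Dp+2)/3$ on an interval of external dimensions $\Dp$
ending at $1/2$, and that the extremal correlator is unique. It follows that all
but finitely many unitary Virasoro minimal models saturate the bound exactly.
We also obtain the conjectured modular bootstrap bound $c/6+1/3$ for $c$ near $4$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper, we show that infinitely many interacting conformal field theories
lie exactly on a conformal bootstrap bound. The bound is the one introduced
in~\cite{RRTV,RV}: given a scalar operator $\phi$ of dimension $\Dp$ in a unitary
two-dimensional theory, it limits the dimension of the lightest nontrivial scalar
in the product $\phi\times\phi$.

The problem can be stated without reference to field theory. Put
$K_p(z)=z^p\,\hyp(p,p;2p;z)$ and $K_0=1$, and consider sums
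\begin{equation}\label{eq:blocks}
  G(z,\bar z)=1+\sum_{(p,J)\neq(0,0)} a_{p,J}
  \big(K_p(z)K_{p+J}(\bar z)+K_{p+J}(z)K_p(\bar z)\big),
\end{equation}
with $a_{p,J}>0$, $p\geq0$ and $J\in2\mathbb{Z}_{\geq0}$, which converge for
independent $z,\bar z\in(0,1)$ and satisfy the crossing equation
\begin{equation}\label{eq:crossing}
  \big((1-z)(1-\bar z)\big)^{\Dp}G(z,\bar z)=(z\bar z)^{\Dp}G(1-z,1-\bar z).
\end{equation}
The term $(p,J)$ has dimension $\Delta=2p+J$ and is a scalar if $J=0$. The
\emph{scalar gap} is the infimum of the dimensions of the scalars in the sum.
The bootstrap bound is the supremum of the scalar gap over all solutions.

Our principal result is Theorem~\ref{thm:gap}. It states that for $\Dp$ near
$\frac12$ the scalar gap is at most
\[
  \Delta_*=\frac{8\Dp+2}{3},
\]
with equality for at most one explicit function $G_*$.

Rychkov and Vichi~\cite{RV} found numerically that the bound passes very close to
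the unitary minimal models, which lie on this line. The line is expected to be
the exact bound for $\frac18\leq\Dp\leq\frac12$. Behan~\cite{Behan} proved that
$G_*$ has an expansion~\eqref{eq:blocks} in this range, as conjectured
in~\cite{LRvR}, so the bound is at least $\Delta_*$. To our knowledge the reverse
inequality was known only at $\Dp=\frac12$. There $G_*$ is a free boson
correlator, and the inequality follows from the one-dimensional functional of
Maz\'a\v{c}~\cite{Mazac}; see~\cite{PZ}. The other exactly solved gap problems for
four-point functions that we know of~\cite{Mazac,MP,CMRS} also have free or
generalized free extremizers. Whether interacting theories exactly saturate bounds
coming from a small set of correlators is singled out as an open problem
in~\cite{Snowmass}. Close numerical agreement does not decide the matter: recent
computations~\cite{GZ} indicate that the three-dimensional Ising model narrowly
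misses its single-correlator bound. Theorem~\ref{thm:minimal} answers the question
affirmatively.

We do not obtain the whole conjectured range. Our interval comes from a
compactness argument and we have not computed its length. In particular, we prove
nothing at the Ising point $\Dp=\frac18$. Nor do we construct an extremal
functional.

\section*{Outline of Paper and Results}

At $\Dp=\frac12$, Maz\'a\v{c}'s functional vanishes on the spectrum of $G_*$. When
$\Dp$ moves, infinitely many points of that spectrum move off the zeros of the
functional, and the resulting error has no definite sign. We control it with a
linear stability estimate: the distance from $G$ to $G_*$ is at most a constant
times a quantity which measures how far the spectrum of $G$ is from that of $G_*$.

Section~\ref{sec:connections} describes $G_*$ and the class of solutions that we
treat. In Section~\ref{sec:symmetric}, we rewrite a solution as a symmetric
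function of three variables and restrict it to a pencil of cubic curves. In
Section~\ref{sec:dispersion}, we derive a dispersion relation on these curves.
Dispersion relations on symmetric cubics are due to Auberson and
Khuri~\cite{AK}, and were brought to conformal field theory in~\cite{GSZ,BS}.
Reconstructing a correlator from a double discontinuity is the subject
of~\cite{CCH,CMRS}. The discontinuity used here differs from the usual one in that
it has double zeros on the spectrum of $G_*$. The stability estimate is proved in
Section~\ref{sec:stability}, and in Section~\ref{sec:gap} we deduce the following.

\begin{theorem*}[Theorem~\ref{thm:gap}]
There is $\delta>0$ such that, for $|\Dp-\frac12|<\delta$, every solution
of~\eqref{eq:blocks} and~\eqref{eq:crossing} has scalar gap at most $(8\Dp+2)/3$.
If equality holds, then $G=G_*$.
\end{theorem*}

Section~\ref{sec:further} contains two further applications. The first concerns
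saturation.

\begin{theorem*}[Theorem~\ref{thm:minimal}]
The bootstrap bound equals $(8\Dp+2)/3$ for $\frac12-\delta<\Dp\leq\frac12$. For all
sufficiently large $m$, the four-point functions of $\phi_{1,2}$ and of
$\phi_{2,1}$ in the diagonal unitary minimal model $\mathcal{M}(m+1,m)$ are the
unique maximizers of the scalar gap at their external dimensions.
\end{theorem*}

The second concerns torus partition functions. Collier, Lin, Wang and
Yin~\cite{CLWY} found the gap bound $c/6+1/3$ numerically for $1\leq c\leq4$, and
the case $c=4$ was proved in~\cite{HMR}.

\begin{theorem*}[Theorem~\ref{thm:modular}]
If $|c-4|<8\delta$, then every compact unitary modular invariant theory with left
and right central charge $c$ has a scalar primary with dimension in
$(0,\frac c6+\frac13]$.
\end{theorem*}

\section{Connections to Radial Expansions and Minimal Models}
\label{sec:connections}

Throughout the paper we write
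\[
  \kappa=\frac{1+4\Dp}{6},\qquad C=\cos\pi\kappa,\qquad\text{so that}\quad
  \Delta_*=4\kappa,
\]
and we assume that $|\kappa-\frac12|\leq\frac1{100}$. Implied constants are
absolute, except that $\ll_G$ allows dependence on the solution.

\subsection{Positive solutions}

We use the radial coordinate of~\cite{HR}, defined by $z=4\rho/(1+\rho)^2$ with
$|\rho|<1$, and likewise $\br$. Set
\[
  t^2=\rho\br,\qquad r=\max(|\rho|,|\br|),\qquad D=(1-\rho^2)(1-\br^2).
\]
Powers of $D$ are products of principal powers of its two factors.

By a \emph{positive solution} we mean a solution of~\eqref{eq:crossing} of the form
\begin{equation}\label{eq:measure}
  G=\int t^{2p}\,\frac{\rho^J+\br^J}{2}\,d\mu(p,J),
\end{equation}
where $\mu$ is a positive measure on $[0,\infty)\times2\mathbb{Z}_{\geq0}$ with
mass $1$ at $(0,0)$ and with $\int s^\Delta d\mu<\infty$ for $0<s<1$. Its scalar
gap is the supremum of those $T$ for which $\mu$ has no mass on scalars with
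$0<\Delta<T$.

Since $K_p(z)=(4\rho)^p\,\hyp(\frac12,p;p+\frac12;\rho^2)$ has nonnegative
coefficients, every solution of the form~\eqref{eq:blocks} is a positive solution.
Any new scalars produced by this re-expansion have $\Delta\geq4>\Delta_*$. It
therefore suffices to treat positive solutions.

Putting $z=\bar z$ in~\eqref{eq:crossing} gives
$\int s^\Delta d\mu\ll_G(1-s)^{-4\Dp}$. Hence $G$ is holomorphic in
$(\rho,\br,\log t)$ for $r<1$, and
\begin{equation}\label{eq:apriori}
  G\ll_G(1-r)^{1-6\kappa}.
\end{equation}

\subsection{The minimal model correlator}

The functions
\[
  y_0=\hyp(\tfrac12-3\kappa,\tfrac12-\kappa;1-2\kappa;z),\qquad
  y_1=z^{2\kappa}\hyp(\tfrac12-\kappa,\tfrac12+\kappa;1+2\kappa;z)
\]
solve a hypergeometric equation which is invariant under $z\mapsto1-z$. By Gauss's
connection formula, $y_0(z)y_0(\bar z)+16^{-2\kappa}Ny_1(z)y_1(\bar z)$ is
invariant under $(z,\bar z)\mapsto(1-z,1-\bar z)$ when
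\[
  N=-16^{2\kappa}\,\frac{\Gamma(1-2\kappa)^2}{\Gamma(1+2\kappa)^2}\,
  \frac{\Gamma(\frac12+\kappa)\Gamma(\frac12+3\kappa)}
       {\Gamma(\frac12-\kappa)\Gamma(\frac12-3\kappa)}.
\]
The singularity of $N$ at $\kappa=\frac12$ is removable, with value $12$, and $N>0$
in our range. Dividing by $((1-z)(1-\bar z))^{\Dp}$ gives a solution $G_*$
of~\eqref{eq:crossing}. This is the four-point function of a Virasoro primary
degenerate at level two~\cite{BPZ}; see also~\cite[\S3.1]{Behan}. A quadratic
transformation gives
\begin{equation}\label{eq:Gstar}
  G_*=D^{-2\Dp}\big(g_0(\rho^2)g_0(\br^2)+Nt^{4\kappa}g_1(\rho^2)g_1(\br^2)\big),
\end{equation}
in which
\[
  g_0=\hyp(\tfrac12-3\kappa,\tfrac12-2\kappa;1-\kappa;\cdot),\qquad
  g_1=\hyp(\tfrac12-\kappa,\tfrac12-2\kappa;1+\kappa;\cdot).
\]
This formula also defines $G_*$ at $\kappa=\frac12$. Both $g_0$ and $g_1$ are
bounded in the unit disc, so $G_*$ satisfies~\eqref{eq:apriori}. Its expansion in
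the monomials of~\eqref{eq:measure} involves only
$p\in2\mathbb{Z}\cup(2\kappa+2\mathbb{Z})$. We call these values of $p$ the
\emph{nodes}.

\section{The Symmetric Correlator}\label{sec:symmetric}

In this section $G$ is either a positive solution or $G_*$. Define
\[
  \Phi=D^\kappa t^{-2\kappa}G,\qquad R=\frac{\Phi}{t^{1/2}+t^{-1/2}}.
\]

\subsection{Three channels}

Consider the point
\begin{equation}\label{eq:k}
  k=(k_1,k_2,k_3)=\frac{\big(4t,\ (1-\rho)(1-\br),\ (1+\rho)(1+\br)\big)}{2(1+t)^2}
\end{equation}
of the complex plane $k_1+k_2+k_3=1$. It satisfies $z\bar z=(k_1/k_3)^2$ and
$(1-z)(1-\bar z)=(k_2/k_3)^2$. Let $\cO_1$ be the open set of
points~\eqref{eq:k} with $r<1$ and $t\neq0$. On $\cO_1$, the functions $t$ and
$\rho+\br$ are coordinates, and $k_1<0$ exactly when $t<0$.

The numbers $(1-\rho)/(1+\rho)=\sqrt{1-z}$ and $(1-\br)/(1+\br)=\sqrt{1-\bar z}$
are the roots of
\begin{equation}\label{eq:quadratic}
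  k_3X^2-\sqrt{1-2k_1}\,X+k_2=0.
\end{equation}
A point with $k_1k_2k_3\neq0$ lies in $\cO_1$ exactly when, for one choice of the
square root, both roots have positive real part.

Taking $|\arg t|<\pi$, we regard $R$ as a holomorphic function on
$\cO_1\setminus\{k_1<0\}$. Since $J$ is even, it is symmetric in $k_2$ and $k_3$.
Define $\cO_2$, $\cO_3$ and the corresponding functions by permuting coordinates.
The overlap $\cO_1\cap\cO_2$ consists of the points proportional to
\[
  \big(\sqrt z\sqrt{\bar z},\ \sqrt{1-z}\sqrt{1-\bar z},\ 1\big),\qquad
  z,\bar z\notin(-\infty,0]\cup[1,\infty),
\]
with principal roots. It is connected, and on it $t=\sqrt\rho\sqrt{\br}$. Therefore
\begin{equation}\label{eq:overlap}
  k_i,k_j\notin(-\infty,0]\qquad\text{on }\cO_i\cap\cO_j\quad(i\neq j).
\end{equation}
For $z,\bar z\in(0,1)$, the function $R$ is a constant multiple of
$(k_1k_2k_3)^\kappa k_1^{-2\Dp}G$. So~\eqref{eq:crossing} says that $R$ is
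symmetric in $k_1$ and $k_2$. The three definitions thus agree on overlaps, and $R$
is a symmetric holomorphic function on
\[
  \Omega=\bigcup_j\big(\cO_j\setminus\{k_j<0\}\big).
\]
We often identify points which differ by a permutation, and we use the invariants
\[
  Y=8k_1k_2k_3,\qquad W=\frac{(1-2k_1)(1-2k_2)(1-2k_3)}{8k_1k_2k_3}.
\]
On $\cO_1$ these are
\begin{equation}\label{eq:YW}
  Y=\frac{4tD}{(1+t)^6},\qquad W=-\frac{(1-t)^2(\rho-\br)^2}{4tD}.
\end{equation}

\begin{lemma}\label{lem:domain}
Suppose that $k_1k_2k_3\neq0$. If $|W|\leq\frac25$, or if the $k_j$ lie in an open
half-plane bounded by a line through $0$, then $k\in\cO_1\cup\cO_2\cup\cO_3$.
\end{lemma}

\begin{proof}
With suitable square roots, $\xi=(\sqrt z,\sqrt{1-z},i)$ and
$\eta=(\sqrt{\bar z},\sqrt{1-\bar z},-i)$ satisfy $\xi\cdot\xi=\eta\cdot\eta=0$,
and $k$ is proportional to the vector with entries $\lambda_j=\xi_j\eta_j$. Rescale
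so that $|\xi|^2=|\eta|^2=2$, and form the unit vectors $n=\Re\xi\times\Im\xi$ and
$m=\Re\eta\times\Im\eta$. Then
\[
  |\xi_j|^2=1-n_j^2,\qquad \bar\xi_2\xi_3=-n_2n_3+in_1,\qquad
  |\xi\cdot\eta|=1-n\cdot m,
\]
and similarly for $\eta$ and for cyclic permutations. The criterion
after~\eqref{eq:quadratic} says that $k\in\cO_1$ exactly when $n_1m_1<0$. Up to
scaling, every pair of null vectors representing $k$ has the form above. By
symmetry, then, $k\in\cO_j$ exactly when $n_jm_j<0$.

Suppose that $u_j=n_jm_j\geq0$ for all $j$, and put $v_j=(n_j^2+m_j^2)/2$. Then
$u_j\leq v_j<1$, $\sum v_j=1$ and $|\lambda_j|\leq1-v_j$. Changing the sign of
$\eta_3$ shows that $|\lambda_1+\lambda_2-\lambda_3|=1+u_1+u_2-u_3$. Hence
\[
  |W|\geq\frac18\prod_j\frac{1+u_1+u_2+u_3-2u_j}{1-v_j}.
\]
The right side is log-concave in $u$, so its minimum on the box $0\leq u_j\leq v_j$
is at a vertex. At $u=0$ it is at least $27/64$. At $u=(0,0,v_3)$ it is
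$(1+v_3)^2/(8(1-v_1)(1-v_2))\geq\frac12$. At $u=(0,v_2,v_3)$ it is at least
$(1+v_2+v_3)^2/(8(v_2+v_3))\geq\frac12$, and at $u=v$ it is $1$. Thus
$|W|\geq27/64>\frac25$.

For the second assertion, note that
\[
  \bar\lambda_2\lambda_3=(u_2u_3-u_1)-i(n_1m_2m_3+m_1n_2n_3).
\]
As $n_jm_j\geq0$, no two of the three cyclic imaginary parts have opposite signs.
If the $\lambda_j$ lie in an open half-plane, the identity
$\sum_{\mathrm{cyc}}\Im(\bar\lambda_2\lambda_3)\lambda_1=0$ forces these imaginary
parts to vanish. All three real parts must then be positive. But
$u_2u_3-u_1\leq0$ if $u_1$ is the largest of the $u_j$.
\end{proof}

\subsection{A pencil of cubics}

Fix $W$ with $|W|\leq\frac25$. The numbers $2k_j$ are the three solutions $\zeta$ of
$y(\zeta)=Y$, where
\begin{equation}\label{eq:cubic}
  y(\zeta)=\frac{\zeta(1-\zeta)^2}{1-(1+W)\zeta},\qquad
  y(\zeta)-Y=\frac{\prod_j(\zeta-2k_j)}{1-(1+W)\zeta}.
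\end{equation}
Let $\gamma_W=y((-\infty,0])$. By Lemma~\ref{lem:domain}, $R$ is a holomorphic
function of $Y\in\mathbb{C}\setminus\gamma_W$.

\begin{lemma}\label{lem:curve}
Let $|W|\leq\frac25$.
\begin{enumerate}
\item Points with invariant $W$ and $k_1<0$ lie in $\cO_1$, and $\gamma_W$ is a
smooth simple arc.
\item For large $|Y|$ the coordinates can be ordered so that $k\in\cO_1$ and
\[
  1-r\asymp|1+\rho|\asymp|1+\br|\asymp|1+t|\asymp|Y|^{-1/4}.
\]
On $\gamma_W$ this holds with $k_1<0$. In particular, $R\ll_G|Y|^\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set of $k_1<0$ for which the point lies in $\cO_1$ is open and contains all
small $k_1$. It is also closed in $(-\infty,0)$. Indeed, a limit point outside
$\cO_1$ would lie in $\cO_2$ or $\cO_3$, and nearby points would
contradict~\eqref{eq:overlap}. This proves the first claim.
By~\eqref{eq:overlap} again, no two coordinates are negative. So $y$ is injective
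on $(-\infty,0]$ and has nonzero derivative there.

As $Y\to\infty$, one coordinate satisfies $2k_3\to1/(1+W)$, and the others satisfy
$k_2\sim-k_1$ and $|k_1|\asymp|Y|^{1/2}$. Order them so that
$\Re((1+W)k_1)\leq\Re((1+W)k_2)$. The roots of~\eqref{eq:quadratic} are then
\[
  (1+o(1))\sqrt{-2(1+W)k_1}\,\big(\sqrt{1+W}\pm\sqrt W\big).
\]
The first square root has argument at most $\pi/4+o(1)$ in absolute value. The
square $w$ of the last factor satisfies $w+w^{-1}=2+4W$, so $\Re w>0$. Both roots
therefore have size $\asymp|Y|^{1/4}$ and lie in a fixed closed subsector of the
right half-plane. This gives the estimates for $\rho$ and $\br$, and
$2k_1=4t/(1+t)^2$ gives the one for $t$. The bound for $R$ follows
from~\eqref{eq:apriori}.
\end{proof}

\section{The Dispersion Relation}\label{sec:dispersion}

In this section and the next two, $G$ is a positive solution with scalar gap at
least $4\kappa$. We write $\wt G=G-G_*$, and similarly $\wt\Phi$ and $\wt R$.

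\subsection{The defect}

Let $U$ be the substitution
\[
  (\rho,\br,\log t)\mapsto(-\rho,\br,\log t+\tfrac{\pi i}2),
\]
and put $Q=U+U^{-1}-2C$. The operator $U$ multiplies the term $(p,J)$ of $\Phi$ by
$e^{\pi i(p-\kappa)}$, so $Q$ multiplies it by
\[
  Q(p)=2\cos\pi(p-\kappa)-2\cos\pi\kappa.
\]
The zeros of $Q(p)$ are the nodes. Hence $Q^2\wt\Phi=Q^2\Phi$, and this function has
nonnegative coefficients.

Define $\nu(p)=2n$ on $[2n-\frac12,2n+\frac12)$ and $\nu(p)=2n+2\kappa$ on
$[2n+\frac12,2n+\frac32)$, so that $|Q(p)|\asymp|p-\nu(p)|$. Call a term
\emph{light} if $\Delta<3$ and \emph{heavy} otherwise. The light terms of $G$ are
the identity, scalars with $2\kappa\leq p<\frac32$, and terms with $J=2$ and
$p<\frac12$. All of them have $p\geq\nu(p)$. We define the \emph{defect}
$\eps=\eps_L+\eps_H$ by
\[
  \eps_L=\int_{\Delta<3}(p-\nu(p))\,d\mu,\qquad
  \eps_H=\int_{\Delta\geq3}Q(p)^2\Delta^{-3-2\kappa}\,d\mu.
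\]
It is finite by~\eqref{eq:apriori}, and
$\int Q(p)^2(1+\Delta)^{-3-2\kappa}d\mu\ll\eps$.

In~\eqref{eq:measure}, replace $t^{2p}$ by its linear Taylor polynomial
$t^{2\nu}(1+2(p-\nu)\log t)$ at $\nu=\nu(p)$. Together with~\eqref{eq:Gstar}, this
gives
\begin{equation}\label{eq:nodes}
  \wt G=f_1+f_2\log t+t^{4\kappa}(f_3+f_4\log t)+\mathcal{E},
\end{equation}
where the $f_i$ are symmetric power series in $\rho^2$ and $\br^2$ which converge
for $r<1$. The gap hypothesis gives $f_1(0)=f_2(0)=0$. The coefficient of $\rho^2$
in $f_2$ lies in $[0,\eps]$. For $r\leq\frac12$, Taylor's theorem bounds the light
and heavy parts of $\mathcal{E}$ by
\begin{equation}\label{eq:remainder}
  \mathcal{E}_L\ll\eps(r^2+|t|^{4\kappa})|\log t|^2,\qquad
  \mathcal{E}_H\ll\eps r^3|\log t|^2.
\end{equation}

\subsection{Two families of arcs}

Let $|W|\leq\frac25$. For $0<s<1$, let $(\rho,\br,t=-s)$ be the point of $\gamma_W$
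given by Lemma~\ref{lem:curve}. Let $A_W(s)$ be the point with the same $\rho,\br$
and with $t=s$. Writing $x=4s/(1+s)^2$, we see from~\eqref{eq:YW}
and~\eqref{eq:cubic} that $A_W(s)$ has $2k_1=x$ and invariants
\begin{equation}\label{eq:A}
  Y(A_W(s))=\frac{x(1-x)}{1+Wx},\qquad W(A_W(s))=(x-1)W.
\end{equation}

For $\theta\neq0$ in the strip $0\leq\Re\theta\leq\pi/4$, define $B_W(\theta)$ by
\[
  \frac1{k_1}=1+\sin\theta,\qquad
  \frac1{k_{2,3}}=\Big(1+\frac1{\sin\theta}\Big)(1+w^{\pm1}),
\]
where $w+w^{-1}=2+4v$ and $v=2W/(1+\cos\theta)$. Note that $|v|<\frac12$, so
$\Re w^{\pm1}>0$.

These points describe the action of $U$. Suppose that $(\rho,\br,t)$ has invariant
$W$ and $t=-e^{\mp i\theta}$. Then $v=(\rho-\br)^2/D$ by~\eqref{eq:YW}, and
\begin{equation}\label{eq:UB}
  (-\rho,\br,\mp it)=B_W(\theta).
\end{equation}
Indeed, both sides have the same $k_1$, and both have
$(k_2-k_3)^2/(k_2+k_3)^2=v/(1+v)$. In particular,
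$U^{\pm1}A_W(s)=B_W(\pm\theta)$ when $s=e^{-i\theta}$.

Let $\cU\subset\Omega$ be the open set on which
\[
  |W|<\tfrac25\qquad\text{and}\qquad\Re(1/k_j)>1-\tfrac1{\sqrt2}\quad(j=1,2,3).
\]

\begin{lemma}\label{lem:arcs}
Let $|W|\leq\frac25$.
\begin{enumerate}
\item $A_W(s)\in\cU$ for $0<s<1$.
\item $B_W(\theta)\in\Omega$ throughout the strip, and $B_W(\theta)\in\cU$ when
$\Re\theta=\pi/4$.
\item $\wt R(B_W(\theta))\ll_G|\theta|^{3/2-7\kappa}$ as $\theta\to0$ in the strip.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The condition on $W$ follows from~\eqref{eq:A}. The numbers $X=1-2k_{2,3}$
satisfy $X(X-x)=(1-x)Wx/(1+Wx)$. The right side has modulus less than $1-x$, so
$|X|<1$. Thus $|1-2k_j|<1$, or equivalently $\Re(1/k_j)>1$, for all $j$.

(2) The numbers $1/k_j$ are proportional to $\sin\theta$, $1+w$ and $1+w^{-1}$. The
first is nonzero with nonnegative real part, and the others have positive real
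part. So the $k_j$ lie in an open half-plane. As their sum is $1$, none is
negative, and Lemma~\ref{lem:domain} gives $B_W(\theta)\in\Omega$.

A direct computation gives
\begin{equation}\label{eq:WB}
  W(B_W(\theta))=\frac{\sin\theta-1}{2\sin^2\theta}
  \Big(1+\frac{2W\cos^2\theta}{1+\cos\theta}\Big).
\end{equation}
Let $\theta=\pi/4+i\tau$ and $H=\cosh\tau$. Then
$|\sin\theta|^2=|\cos\theta|^2=H^2-\frac12$, while
$|\sin\theta-1|=H-1/\sqrt2$ and $|1+\cos\theta|=H+1/\sqrt2$. Hence
\[
  |W(B_W(\theta))|\leq\frac{\frac12+\frac25(H-1/\sqrt2)}{H+1/\sqrt2}<\frac25,
\]
because $\frac25\sqrt2>\frac12$.

On this line $1+\sin\theta$, $1+1/\sin\theta$ and $1+w^{\pm1}$ all have real part
greater than $1$. We have
\[
  |\tan\arg(1+1/\sin\theta)|
  =\frac{|\sinh\tau|}{\sqrt2\sinh^2\tau+1/\sqrt2+H}<\frac13,
\]
and $(1+w)^2=4(1+v)w$ gives $|\arg(1+w^{\pm1})|<\pi/3$. It follows that
$\Re(1/k_{2,3})>1-1/\sqrt3>1-1/\sqrt2$.

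(3) As $\theta\to0$ we have $k_1\to1$ and $|k_2|\asymp|k_3|\asymp|\theta|$. It
suffices to treat sequences along which $k_j/|k_j|\to e_j$. The argument of (2)
shows that $1,e_2,e_3$ lie in an open half-plane. So $\Re e_2>0$, or $\Re e_3>0$, or
$\Im e_2\Im e_3>0$. In these three cases apply~\eqref{eq:quadratic} to the
orderings $(k_3,k_2,k_1)$, $(k_2,k_3,k_1)$ and $(k_1,k_2,k_3)$ respectively. The
roots are asymptotic to $(1,k_2)$, $(1,k_3)$ and $\pm(i/k_3,-ik_2)$. In the
corresponding channel,
\[
  1-r\gg|\theta|,\qquad|D|\ll|\theta|,\qquad|t|\gg|\theta|,\qquad|1+t|\gg1.
\]
Now use~\eqref{eq:apriori}.
\end{proof}

Let $\cN$ be the set of points of $\Omega$ which have $r<\frac1{10}$ in one of the
three channels. Each arc $A_W$, and each arc $B_W(\pi/4+i\mathbb{R})$, tends at both
ends to a permutation of $(0,\frac12,\frac12)$, uniformly in $W$. So the points of
these arcs outside $\cN$, for all $|W|\leq\frac25$, form a compact set
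$\mathcal{K}\subset\cU$. This set does not depend on $\kappa$ or $G$. We measure the
distance from $G$ to $G_*$ by
\[
  M=\max_i\sup_{r\leq1/10}|f_i|+\sup_{\mathcal{K}}|\wt R|.
\]

On the part of $\cN$ where $|W|\leq1$, equation~\eqref{eq:YW} gives
$r^2\ll|t|\asymp|Y|$. There, \eqref{eq:nodes} and~\eqref{eq:remainder} give
$\wt R\ll(M+\eps)|t|^{3/2-2\kappa}|\log t|^2$. Consequently
\begin{equation}\label{eq:onarcs}
  \wt R\ll(M+\eps)|Y|^{1/3}\qquad\text{on }\mathcal{K}\cup(\cN\cap\{|W|\leq1\}).
\end{equation}
This set contains both families of arcs.

\subsection{The relation}

Given $Y$ and $W$, put $\zeta=2/(1-\cos\theta)$ and $y=y(\zeta)$, and define
\[
  \omega=\frac1{2\pi i}\,\frac{Y\,dy}{y(y-Y)}.
\]
This is a meromorphic differential in $\theta$, invariant under
$\theta\mapsto-\theta$. With $s=e^{-i\theta}$ in the first two integrals below, set
\begin{align*}
  I_Q&=\int_0^{-i\infty}\frac{(Q^2\Phi)(A_W(s))}{2\sin(\theta/2)}\,\omega,\qquad
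  I_A=\int_0^{-i\infty}\cot(\theta/2)\,\wt R(A_W(s))\,\omega,\\
  I_B&=\int_{\pi/4+i\infty}^{\pi/4-i\infty}\Lambda(\theta)\,\omega,\qquad
  \text{where}\quad
  \Lambda(\theta)=\frac{\cos(\pi/4-\theta/2)}{\sin(\theta/2)}\,\wt R(B_W(\theta)).
\end{align*}

\begin{theorem}\label{thm:dispersion}
For $k\in\cU$ with invariants $Y$ and $W$, we have
\begin{equation}\label{eq:dispersion}
  \wt R(k)=I_Q-(2+4C^2)I_A+4CI_B.
\end{equation}
For any other $k\in\Omega$ with $|W|\leq\frac25$ for which $\omega$ has no pole on the
contours, the same formula holds after adding $8\pi iC$ times the sum of the
residues of $\Lambda\omega$ in $0<\Re\theta<\pi/4$.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:curve} and~\eqref{eq:onarcs}, we may apply Cauchy's formula to
$\wt R/Y$ on $\mathbb{C}\setminus\gamma_W$. As $\theta$ runs from $0$ to $-i\infty$,
the variable $\zeta=-4s/(1-s)^2$ runs from $-\infty$ to $0$. The sides $\zeta\pm i0$
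correspond to $t=e^{\pm\pi i}s$. Hence
\[
  \wt R(k)=\int_0^{-i\infty}
  \frac{\big((U^2+U^{-2})\wt\Phi\big)(A_W(s))}{2\sin(\theta/2)}\,\omega.
\]
Now substitute
\[
  U^2+U^{-2}=Q^2-(2+4C^2)+4C(U+U^{-1}).
\]
The first two terms give $I_Q$ and $I_A$. By~\eqref{eq:UB}, the integrand coming from
$U+U^{-1}$ is $(\Lambda(\theta)-\Lambda(-\theta))\omega$. Its integral is therefore
$\int_{i\infty}^{-i\infty}\Lambda\omega$.

We shift this contour to $\Re\theta=\pi/4$. The function $\Lambda$ is holomorphic in
the strip by Lemma~\ref{lem:arcs}(2). Near $\theta=0$ we have
$\omega\ll|\theta|^3|d\theta|$, so Lemma~\ref{lem:arcs}(3) makes the integrand
$O_G(|\theta|^{7/2-7\kappa})$, and this exponent exceeds $-1$. As
$\Im\theta\to\pm\infty$, the integrand decays exponentially by~\eqref{eq:WB}
and~\eqref{eq:onarcs}. Finally, \eqref{eq:cubic} shows that $\omega$ has a pole in
the strip only where $1-\cos\theta=1/k_j$ for some $j$. Since
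$\Re\cos\theta\geq1/\sqrt2$, there is no such pole when $k\in\cU$.
\end{proof}

The relation improves the bounds defining $M$ to bounds on larger sets.

\begin{proposition}\label{prop:gain}
We have $\wt R\ll M+\eps$ on each compact subset of $\cU$, with a constant depending
only on that subset. We also have $f_i\ll M+\eps$ for $r\leq\frac19$.
\end{proposition}

\begin{proof}
Suppose that $|Y|\ll1$ and that $\prod_j|\zeta-2k_j|\gg d(1+|\zeta|)^3$ on both
contours. Then~\eqref{eq:cubic} gives $\omega\ll d^{-1}(1-s)^3ds/s$ on the first and
$\omega\ll d^{-1}|d\theta|$ on the second. So~\eqref{eq:onarcs} gives
$I_A,I_B\ll(M+\eps)/d$.

For small $s$, we have $r^2\ll s$ at $A_W(s)$, and hence
$Q^2\Phi\ll\eps s^{1-2\kappa}$. For the remaining $s$, Lemma~\ref{lem:curve} gives
$D\ll(1-s)^2$ and $r\leq1-c_0(1-s)$ for an absolute $c_0>0$. Thus
\[
  d\,|I_Q|\ll\eps+\int Q(p)^2\int_0^1(1-s)^{2+2\kappa}e^{-c_0(1-s)\Delta}\,ds\,d\mu
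  \ll\eps.
\]
On a compact subset of $\cU$ we may take $d\gg1$, which proves the first claim.

Next let $|\rho|=|\br|=\frac18$ and $|\arg t|<\pi$. Then $|W|\leq8/49$ and
$|1-2k_{2,3}|\leq32/49$. We may therefore take $d$ to be the distance from $\arg t$
to $\frac\pi4\mathbb{Z}$, which we assume is nonzero. The only possible pole of
$\omega$ in the strip is a simple pole at $t=-e^{\mp i\theta}$, and it is present only
if $|\arg t|>3\pi/4$. By~\eqref{eq:UB}, its contribution is then
$O(|\wt R(U^{\mp1}k)|)$. The point $U^{\mp1}k$ lies on the same torus, has the same
$d$, and produces no pole. So in all cases $\wt G\ll(M+\eps)/d$.

Apply this bound and~\eqref{eq:nodes} at the four $U$-translates of a point which
have $|\arg t|<\pi$. The $f_i$ take the same values at all four. The resulting linear
system has a confluent Vandermonde determinant of size
$\asymp|e^{2\pi i\kappa}-1|^4\gg1$. Hence $f_i\ll(M+\eps)/d$ on the torus. Since
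$\log|f_i|$ is bounded by its Poisson integral and $\log(1/d)$ is integrable, the
second claim follows.
\end{proof}

\section{Stability}\label{sec:stability}

We now show that the defect controls the distance to $G_*$.

\begin{theorem}\label{thm:stability}
If $\kappa$ is sufficiently close to $\frac12$, then $M\ll\eps$ for every positive
solution with scalar gap at least $4\kappa$.
\end{theorem}

A failure of this estimate would produce a nonzero solution of a homogeneous
problem at $\kappa=\frac12$. We first solve the one-variable problems to which that
problem reduces.

\subsection{A uniqueness lemma}

\begin{lemma}\label{lem:unique}
Let $n\geq0$ be an integer. Let $F(z)=F(1-z)$ be holomorphic off
$(-\infty,0]\cup[1,\infty)$, with continuous boundary values $F_\pm$ away from $0$ and
$1$, and suppose that
\begin{equation}\label{eq:jump}
  (1-x)^{2-4n}(F_++F_-)\Big(\frac x{x-1}\Big)=2F(x)\qquad(0<x<1).
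\end{equation}
Suppose that $F(z)=O(|z|^{7/6-2n}|z|/|\Im z|)$ as $z\to\infty$, and that
$F(z)=O(|\log z|)$ as $z\to0$. If $n=1$, suppose also that $F$ has a limit at $0$.
If $n=0$, suppose that $F(z)=O(|z^2\log z|)$ there. Then $F=0$.
\end{lemma}

\begin{proof}
On $\mathbb{C}\setminus\mathbb{R}$ put $\sigma F(z)=(1-z)^{2-4n}F(1/(1-z))$. The
operator $\sigma$ has order $3$. The underlying M\"obius map preserves each
half-plane and permutes the three intervals of $\mathbb{R}\setminus\{0,1\}$. By the
symmetry of $F$ and~\eqref{eq:jump}, the functions $F$, $\sigma F$ and $\sigma^2F$
have the same sum of boundary values on $(0,1)$. Applying $\sigma$ shows that the
same is true on the other two intervals. Thus
\[
  E=\sgn(\Im z)\,(F-\sigma F)
\]
extends holomorphically to $\mathbb{C}\setminus\{0,1\}$, and
$E+\sigma E+\sigma^2E=0$.

Near $0$ we have $\sigma F(z)=(1-z)^{2-4n}F(z/(z-1))$. So $E$ is regular at $0$, and
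$E(0)=0$ if $n\leq1$. In estimating $E$ at $1$ and $\infty$, we may discard angular
factors such as $|z|/|\Im z|$, since their logarithms are integrable and $\log|E|$
is subharmonic. The hypotheses give $E=O(|1-z|^{5/6-2n})$ at $1$ and
$E=O(|z|^{7/6-2n})$ at $\infty$. Hence $E=a(1-z)^{1-2n}$ for a constant $a$. If
$n\leq1$, then $a=E(0)=0$. If $n\geq2$, then
\[
  0=E+\sigma E+\sigma^2E=a\,\frac{z^{2n-1}+(1-z)^{2n-1}-1}{(z(1-z))^{2n-1}},
\]
and again $a=0$.

So $F=\sigma F$, which continues $F$ across both cuts. Therefore $F$ is entire and
$O(|z|^{7/6-2n})$. This gives $F=0$ if $n\geq1$. If $n=0$, then $F$ is linear with a
double zero.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:stability}}

If the theorem fails, there is a sequence of solutions with $\kappa\to\frac12$, $M>0$
and $\eps/M\to0$. By Proposition~\ref{prop:gain} and Montel's theorem, we may assume
that $\wt R/M\to R^\infty$ on $\cU$ and that $f_i/M\to f_i^\infty$ for $r<\frac19$,
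locally uniformly. By the definition of $M$, these limits are not all zero.

For $\rho$ and $\br$ near a small positive number, $R^\infty$ equals
$D^{1/2}t^{-1/2}G^\infty/(1+t)$, where
\begin{equation}\label{eq:limit}
  G^\infty=P+P'\log t,\qquad P=f_1^\infty+\rho\br f_3^\infty,\qquad
  P'=f_2^\infty+\rho\br f_4^\infty.
\end{equation}
Both $P$ and $P'$ are $O(r^2)$, and the coefficient of $\rho^2$ in $P'$ is zero. If
$R^\infty$ vanished, then so would $P$ and $P'$, and by parity so would every
$f_i^\infty$. Hence $R^\infty\neq0$.

Let $g(x,W)=R^\infty(A_W(s))$, where $x=4s/(1+s)^2$. This is holomorphic in
$|W|<\frac25$, and $g\ll(x(1-x))^{1/3}$ by~\eqref{eq:A} and~\eqref{eq:onarcs}. We have
$\cot(\theta/2)=i(1-x)^{-1/2}$ and $C\to0$. So dominated convergence
in~\eqref{eq:dispersion} gives
\[
  R^\infty(k)=-2i\int_0^{-i\infty}(1-x)^{-1/2}g(x,W)\,\omega\qquad(k\in\cU).
\]
In particular $g\neq0$. Write $g=W^ng_n(x)+O(W^{n+1})$ with $g_n\neq0$. Then near
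$W=0$ and $0<Y\leq\frac14$, we have $R^\infty=W^nR_n(Y)+O(W^{n+1})$, in which
\begin{equation}\label{eq:Rn}
  R_n(Y)=-\frac1\pi\int_{-\infty}^0\frac{g_n(x)}{\sqrt{1-x}}\,\frac{Y\,dy}{y(y-Y)},
  \qquad y=-\frac x{(1-x)^2}.
\end{equation}
Evaluating this expansion at $A_W(s)$ and using~\eqref{eq:A}, we find that
\begin{equation}\label{eq:gn}
  g_n(x)=(x-1)^nR_n(x(1-x)).
\end{equation}

Formula~\eqref{eq:Rn} defines $R_n$ off $(-\infty,0]$. Put $F(z)=Y^{1/2-n}R_n(Y)$ with
$Y=z(1-z)$. We check the hypotheses of Lemma~\ref{lem:unique}.
By~\eqref{eq:gn}, $g_n$ is real analytic, so $R_n$ has continuous boundary values
with jump $-2i(1-x)^{-1/2}g_n(x)$. Substituting~\eqref{eq:gn} into this jump
gives~\eqref{eq:jump}. Cauchy's estimate in $W$ shows that the jump is
$O(|y|^{1/12})$, which gives the required bound at infinity.

Finally, \eqref{eq:YW} shows that $G^\infty$ vanishes to order $2n$ along $\rho=\br$.
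The same is then true of $P$ and $P'$ separately, so we may write
$P=(\rho-\br)^{2n}P_n$ and $P'=(\rho-\br)^{2n}P_n'$. Near $z=0$, with $z=4t/(1+t)^2$,
it follows that $F(z)$ is a holomorphic function times
\[
  P_n(t,t)+P_n'(t,t)\log t.
\]
This is $O(|\log z|)$, and it is $O(|z^2\log z|)$ if $n=0$. If $n=1$, then $P_1'(0,0)$
is the coefficient of $\rho^2$ in $P'$, which vanishes, so $F$ has a limit at $0$.

Lemma~\ref{lem:unique} gives $F=0$. Then $g_n=0$ by~\eqref{eq:gn}, a contradiction.
\qed

\section{Application to the Scalar Gap}\label{sec:gap}

\subsection{Statement of result}

\begin{theorem}\label{thm:gap}
There is $\delta>0$ such that, for $|\Dp-\frac12|<\delta$, every positive solution has
scalar gap at most $(8\Dp+2)/3$. If equality holds, then $G=G_*$.
\end{theorem}

\begin{proof}
Let $G$ have scalar gap at least $4\kappa$. On the diagonal $\rho=\br=t$, we associate
to $\Phi$ the function
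\[
  F(z)=z\sqrt{1-z}\,\Phi=2\sqrt{z(1-z)}\,R.
\]
Crossing says that $F(z)=F(1-z)$. Put
\[
  \psi(z)=\frac{2+z+2z^2}{z^3},\qquad
  \Psi(z)=\psi(z)+\psi(1-z)=\frac{2-5z(1-z)}{z^3(1-z)^3},
\]
and define
\[
  \cL[F]=2\int_{1/2}^1\psi(z)\big(F(z)-F(1-z)\big)\,dz
  -\sum_\pm\int_{1/2}^{1/2\pm i\infty}\Psi(z)F(z)\,dz.
\]
This is Maz\'a\v{c}'s functional for external dimension $\frac12$~\cite{Mazac}, written
in the manner of~\cite{MP}. By~\eqref{eq:apriori}, we have $F\ll_G|z|^{1+2\kappa}$ for
large $z$ with $\Re z\leq\frac12$, and $F\ll_G(1-z)^{1-2\kappa}$ as $z\to1^-$. So the
integrals converge, and the substitution $z\mapsto1-z$ shows that $\cL$ annihilates
symmetric functions.

Split $\wt G$ into the contributions of the light and heavy terms of $G$ and $G_*$,
and split $\wt\Phi$ and $\wt F$ accordingly. Propositions~\ref{prop:light}
and~\ref{prop:heavy} below give, for an absolute $c_1>0$,
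\[
  0=\cL[\wt F_L]+\cL[\wt F_H]\geq c_1\eps-O\big(|C|(M+\eps)\big).
\]
By Theorem~\ref{thm:stability}, the error is $O(|C|\eps)$. So $\eps=0$ when $|C|$ is
small, and then $M=0$. Now~\eqref{eq:nodes} and~\eqref{eq:remainder} give $G=G_*$.
Moreover, $f_3(0)=\eps_L=0$ says that $\mu$ has mass $N>0$ at the scalar of dimension
$4\kappa$. The gap is therefore exactly $4\kappa$.
\end{proof}

It remains to prove the two propositions. Both rest on the following identity.
Suppose that $F$ is not necessarily symmetric, but has the growth described above
and is $O(|z|^a)$ at $0$ for some $a>2$. We rotate the vertical rays onto the real
axis and use $\Psi(z/(z-1))=-(1-z)^4\psi(z)$. This gives
\begin{equation}\label{eq:sumrule}
\begin{split}
  \cL[F]&=\int_0^1\psi(z)\Big(2F(z)-(1-z)^2(F_++F_-)\big(\tfrac z{z-1}\big)\Big)dz\\
  &=\int_0^1b(s)\,\big((U+U^{-1})^2\Phi\big)(A_0(s))\,ds,
\end{split}
\end{equation}
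where $z=4s/(1+s)^2$ and $b(s)=(2+z+2z^2)(1-s)^2/(4s^2)$.

Let $\alpha(\Delta)$ be the value of $\cL$ on the function $F$ associated to a single
term of dimension $\Delta$. It is analytic in $(\Delta,\kappa)$ for $\Delta>0$. For
$\Delta>1+2\kappa$, equation~\eqref{eq:sumrule} gives
\begin{equation}\label{eq:alpha}
\begin{split}
  \alpha(\Delta)&=\big(2+2\cos\pi(\Delta-2\kappa)\big)\beta(\Delta),\\
  \beta(\Delta)&=\int_0^1b(s)(1-s^2)^{2\kappa}s^{\Delta-2\kappa}\,ds.
\end{split}
\end{equation}

\subsection{Light term}

\begin{proposition}\label{prop:light}
For $\kappa$ near $\frac12$, we have $\cL[\wt F_L]\geq c_1\eps_L-O(|C|M)$.
\end{proposition}

\begin{proof}
The identity terms of $G$ and $G_*$ cancel. Let $a_1=f_3(0)$, and let $a_2$ be twice
the coefficient of $\rho^2$ in $f_1$. Then $a_1,a_2\ll M$, and
\[
  \cL[\wt F_L]=a_1\alpha(4\kappa)+a_2\alpha(2)
  +\int_{0<\Delta<3}\big(\alpha(\Delta)-\alpha(\Delta_0)\big)\,d\mu,
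\]
where $\Delta_0=2\nu(p)+J\in\{4\kappa,2\}$ and $\Delta\geq\Delta_0$.

At $\kappa=\frac12$, we have $\beta(\Delta)\sim1/(2(\Delta-2))$ as $\Delta\to2^+$.
So~\eqref{eq:alpha} gives $\alpha(2)=0$, $\alpha'(2)=\pi^2/2$ and $\alpha>0$ on
$(2,3]$. It follows that $\alpha(4\kappa)$ and $\alpha(2)$ are $O(|C|)$. By continuity
of divided differences, it also follows that
$\alpha(\Delta)-\alpha(\Delta_0)\gg\Delta-\Delta_0$ on $[\Delta_0,3]$ for $\kappa$ near
$\frac12$.
\end{proof}

\subsection{Heavy term}

\begin{proposition}\label{prop:heavy}
We have $\cL[\wt F_H]\geq c_1\eps_H-O(|C|(M+\eps))$.
\end{proposition}

\begin{proof}
Since $\wt F_H\ll_G|z|^{4-2\kappa}$ at $0$, we may use~\eqref{eq:sumrule}. Write
\[
  (U+U^{-1})^2=Q^2+4C(U+U^{-1})-4C^2.
\]
The term $Q^2$ contributes $\int_{\Delta\geq3}Q(p)^2\beta(\Delta)\,d\mu$. This is
$\gg\eps_H$, because $\beta(\Delta)\asymp\Delta^{-3-2\kappa}$. It remains to show that
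the integrals of $b\,\wt\Phi_H$ and of $b\,(U+U^{-1})\wt\Phi_H$ are $O(M+\eps)$.

For $s\leq\frac1{20}$, equations~\eqref{eq:nodes} and~\eqref{eq:remainder} bound
$\wt\Phi_H$ and $U^{\pm1}\wt\Phi_H$ by $O((M+\eps)s^{3-2\kappa}|\log s|^2)$. This
suffices, as $b\ll s^{-2}$.

For $s\geq\frac1{20}$, the functions $\wt\Phi_L$ and $U^{\pm1}\wt\Phi_L$ are
$O(M+\eps)$, so we may replace $\wt\Phi_H$ by $\wt\Phi$. The integral of $b\,\wt\Phi$
is then bounded by~\eqref{eq:onarcs}. For the other integral put $s=e^{-i\theta}$. Then
$b(s)\,ds=b_1(\theta)\,d\theta$, where $b_1$ is even, holomorphic in $|\Re\theta|<\pi$,
and $O(|\theta|^2)$ at $0$. By~\eqref{eq:UB}, the integral is
\[
  \int_{-i\log20}^{i\log20}2\,b_1(\theta)\cos(\pi/4-\theta/2)\,
  \wt R(B_0(\theta))\,d\theta.
\]
By Lemma~\ref{lem:arcs}, we may move the contour to the other three sides of the
rectangle whose right side is on $\Re\theta=\pi/4$. On the horizontal sides,
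$B_0(\theta)$ has $|\rho|=|\br|=\frac1{20}$. So~\eqref{eq:onarcs} applies on all three
sides, and the integral is $O(M+\eps)$.
\end{proof}

\section{Further Applications}\label{sec:further}

Throughout this section, $\delta$ is the constant of Theorem~\ref{thm:gap}.

\subsection{Minimal models}

\begin{theorem}\label{thm:minimal}
The bootstrap bound equals $(8\Dp+2)/3$ for $\frac12-\delta<\Dp\leq\frac12$. For all
sufficiently large $m$, the four-point functions of $\phi_{1,2}$ and of $\phi_{2,1}$
in the diagonal unitary minimal model $\mathcal{M}(m+1,m)$ are the unique maximizers
of the scalar gap at their external dimensions.
\end{theorem}

\begin{proof}
Behan~\cite{Behan} proved that, for $\frac18\leq\Dp\leq\frac12$, all coefficients of
$G_*$ in the basis of~\eqref{eq:blocks} are nonnegative. Together with
Theorem~\ref{thm:gap}, this gives the first statement.

The fields $\phi_{1,2}$ and $\phi_{2,1}$ are degenerate at level two and have
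dimensions $\frac12-\frac3{2(m+1)}$ and $\frac12+\frac3{2m}$. Their four-point functions
are $G_*$~\cite{BPZ}, and they have the form~\eqref{eq:blocks} by unitarity. Both
dimensions lie within $\delta$ of $\frac12$ when $m$ is large.
\end{proof}

\subsection{Torus partition functions}

Let $q=e^{2\pi i\tau}$ and $\bar q=e^{2\pi i\tau'}$, with $\tau$ and $\tau'$ in the upper
half-plane. The partition function of a compact unitary modular invariant theory is a
convergent sum
\[
  Z(\tau,\tau')=\sum d_{h,\bar h}\,q^{h-c/24}\bar q^{\,\bar h-c/24}
  =Z(-1/\tau,-1/\tau')
\]
over a discrete set of weights $h,\bar h\geq0$ with $h-\bar h\in\mathbb{Z}$, in which
$d_{h,\bar h}>0$ and $d_{0,0}=1$. We will not need the $d_{h,\bar h}$ to be integers.

\begin{theorem}\label{thm:modular}
If $|c-4|<8\delta$, then $Z$ contains a term with $h=\bar h$ and
$0<h+\bar h\leq\frac c6+\frac13$. Such a state is a Virasoro primary.
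\end{theorem}

\begin{proof}
After averaging, we may assume that $Z$ is symmetric in $\tau$ and $\tau'$. As
in~\cite{HMR}, we pass to the sphere by putting $z=\lambda(\tau)$ and
$\bar z=\lambda(\tau')$, where $\lambda$ is the modular lambda function. Set
\[
  G=\Big(\frac{z^2\bar z^2}{2^{16}(1-z)(1-\bar z)}\Big)^{c/24}Z
  =\prod_{n\geq1}(1+q^n)^c(1+\bar q^{\,n})^c\sum d_{h,\bar h}\,q^h\bar q^{\,\bar h}.
\]
This satisfies~\eqref{eq:crossing} with $\Dp=c/8$. The product has nonnegative
coefficients, since $\prod(1+q^n)=\prod(1-q^{2n-1})^{-1}$.

Landen's transformation gives $\rho^2=\lambda(2\tau)$. As a function of $\rho^2$, the
logarithm $\log(16q/\rho^2)$ vanishes at $0$, is holomorphic off $[1,\infty)$, and has
logarithmic growth. On the upper side of the cut, $2\tau$ lies on the semicircle
joining $0$ to $1$, so the imaginary part of the logarithm lies in $(0,\pi)$. By
Cauchy's formula, its Taylor coefficients are nonnegative. Hence $q^h$ is $\rho^{2h}$
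times a series in $\rho^2$ with nonnegative coefficients, and $G$ is a positive
solution.

The scalars of $G$ with $\Delta<4$ come from terms of $Z$ with $h=\bar h$, and have
$\Delta=2(h+\bar h)$. Theorem~\ref{thm:gap} provides one with $0<\Delta\leq(c+2)/3$.
A scalar descendant has $h=\bar h\geq1$, so the corresponding state is primary.
\end{proof}

\end{document}
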